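\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}^+(V)}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Conv}{\mathfrak{X}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\newtheorem*{thm}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
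\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\title[Projective deformations approximate every convex body]{Projective deformations of hyperbolic manifolds approximate every convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a closed arithmetic hyperbolic manifold of simplest type, of any dimension $n\geqslant 2$. We show that the convex domains obtained by deforming the hyperbolic structures of its finite covers are dense in the space of all properly convex open sets. In particular, divisible convex sets are dense in every dimension. To each generic rational polyhedron $P$ of $\HH^n$, whatever its dihedral angles, we attach a finite cover and an explicit line in its moduli space, along which the domain goes from $P$ to the polar of $P$.
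\end{abstract}

\maketitle

\section{Introduction}

A properly convex open subset $\Omega$ of real projective $n$-space is \emph{divisible} if some discrete group of projective transformations preserves it with compact quotient. The group is then said to \emph{divide} $\Omega$. The first example is the ellipsoid, which is divided by every cocompact lattice of the hyperbolic space $\HH^n$. Divisibility is a severe constraint. By Benz\'ecri \cite{Bz}, a divisible convex set with $C^2$ boundary is an ellipsoid. Moreover, divisible convex sets come in countably many finite-dimensional families, whereas convex sets form an infinite-dimensional space.

There are two classical ways to deform a hyperbolic lattice into a group dividing another convex set. The first is due to Vinberg \cite{Vin71}. It applies to a group generated by the reflections in the faces of a polyhedron, and consists in moving the faces and the reflections while keeping the dihedral angles. Marquis \cite{Mar} determined the resulting moduli space for the polyhedra obtained from a tetrahedron by successive truncations, and found cells of arbitrarily large dimension. Other families are treated in \cite{CL,CLM,Seo}. This method needs angles that are submultiples of $\pi$, and compact hyperbolic polyhedra with such angles exist only in bounded dimension.

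The second way is the bending of Johnson and Millson \cite{JM} along closed totally geodesic hypersurfaces. It works in every dimension. Bendings along disjoint hypersurfaces can be performed together, and so can bendings along orthogonal ones (see \cite{Bobb}). At any other crossing the bending matrices do not commute. Many closed hyperbolic manifolds, on the other hand, do not deform at all \cite{CLT,HP}.

These constructions raise the following problem: which shapes can a divisible convex set have, and how many of them are reached by deforming a hyperbolic manifold? We show that, up to an arbitrarily small error, every shape is reached, and that a single commensurability class is enough.

\begin{thm}[Corollary \ref{dense}]
Let $n\geqslant 2$ and let $\Lambda$ be a cocompact arithmetic lattice of simplest type of $\HH^n$. Every properly convex open set of dimension $n$ is a Hausdorff limit of strictly convex sets divided by deformations of finite index subgroups of $\Lambda$.
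\end{thm}

For surfaces this is no surprise, since their moduli spaces grow with the genus. For $n\geqslant 3$, to our knowledge, it was not known that divisible convex sets are dense, even with no restriction on the dividing group. The deformed groups can be taken Zariski dense and with integral coefficients. For $n=3$ and a suitable $\Lambda$, they are closed hyperbolic $3$-manifold groups in $\SL_4(\Z)$. For earlier Zariski dense integral examples, see \cite{BL,Lee}.

The theorem follows from a more precise statement, which produces a deformation from a polyhedron with no Coxeter condition on its angles.

\begin{thm}[Theorem \ref{main}]
Let $P$ be a compact polyhedron of $\HH^n$ that is generic and rational over the field of definition of $\Lambda$. There are a finite index subgroup $\Gamma$ of $\Lambda$ and representations $\rho_\lambda\colon\Gamma\to\SL_{n+1}(\R)$, whose coefficients are Laurent polynomials in $\lambda>0$, with the following properties. The representation $\rho_1$ is the inclusion, and $\rho_\lambda(\Gamma)$ divides a convex set $\Omega_\lambda$ which tends to $P$ as $\lambda\to0$ and to the polar of $P$ as $\lambda\to\infty$.
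\end{thm}

The closest result we know is that of Nie \cite{Nie}. He showed that the convex sets of the deformable hyperbolic Coxeter simplices, which exist for $n\leqslant4$, degenerate to the simplex. Our deformations are bendings along a branched totally geodesic complex. Such deformations go back to the stamping of Apanasov \cite{Apa}, and their equations have been studied by Bart and Scannell \cite{BS} and by Monroe \cite{Mon}. Kapovich \cite{Kap} and Blayac and Viaggi \cite{BV} bend along hypersurfaces with common boundary to obtain convex projective structures on manifolds that are not hyperbolic. In all these situations there is a matrix equation for each stratum of codimension $2$. What is new here is a way to solve all these equations exactly, with strata of every codimension and with arbitrary angles.

The idea is as follows. Subdivide $\HH^n$ according to the face of $P$ that contains the nearest point. On each region, multiply by $\lambda$ the directions normal to that face. This flattens the ellipsoid onto $P$, but it is not periodic. To make it periodic, we propagate each wall of the subdivision by an arithmetic group. We then meet the corners of $P$ from the wrong side, with supplementary angles. Near such a corner, however, the walls form the nearest point subdivision of another simplicial cone, so the equations still hold. What remains is to find a finite cover in which the walls have no other crossings. For this we use the cubulation of Bergeron, Haglund and Wise \cite{BHW}, and ideas of Haglund and Wise \cite{HW} and of Shepherd \cite{She}.

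Here is the plan of the paper. Part \ref{recall} contains definitions and recalls the convexity criterion of Koszul. In Part \ref{results} we state the main theorem and deduce its corollaries. Part \ref{proof} is devoted to its proof. Part \ref{examples} gives examples, with applications to volume and to curvature.

\section{Notion of projective deformation}\label{recall}

\subsection{The convex sets of $\PP$}

Let $V=\R^{n+1}$ with $n\geqslant2$, and let $\PP$ be the sphere of half-lines of $V$. A subset of $\PP$ is \emph{properly convex} if it is convex and bounded in some affine chart. We write $\Conv$ for the space of nonempty properly convex open sets, with the Hausdorff distance between closures. We identify a convex body with its interior when we regard it as a point of $\Conv$. Polyhedra are dense in $\Conv$, and ellipsoids form a closed subset.

\begin{theo}[Benoist \cite{Ben00,Ben03,Ben04}]\label{benoist}
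Let $\Gamma<\SL(V)$ be a Gromov hyperbolic group dividing $\Omega\in\Conv$. Then $\Omega$ is strictly convex with $C^1$ boundary. If $\Omega$ is not an ellipsoid, $\Gamma$ is Zariski dense in $\SL(V)$.
\end{theo}

\subsection{Arithmetic lattices}

Let $k\subset\R$ be a totally real number field, with ring of integers $\OO$. Let $\la\cdot,\cdot\ra$ be a symmetric bilinear form on $V$ with coefficients in $\OO$, and let $q(x)=\la x,x\ra$. We assume that $q$ has signature $(n,1)$, that its other Galois conjugates are positive definite, and that $q$ does not vanish on $k^{n+1}\setminus\{0\}$. The last condition is automatic if $k\neq\Q$.

Let $\C$ be one component of $\{q<0\}$, and $\HH^n$ its image in $\PP$. The \emph{polar} of $\Omega\in\Conv$ is
\[
\Omega^*=\{[z]\mid \la z,x\ra<0\text{ for all }[x]\in\overline\Omega\}.
\]
The group $\Gamma_q$ of elements of $\SL_{n+1}(\OO)$ that preserve $q$ and $\C$ is a cocompact lattice of $\HH^n$. Up to conjugation, the \emph{cocompact arithmetic lattices of simplest type} are the groups commensurable with some $\Gamma_q$. They exist in every dimension. The form $q$ is fixed from now on.

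A hyperplane of $\HH^n$ is \emph{rational} if it has a normal vector in $k^{n+1}$. The $\Gamma_q$-orbit of a rational hyperplane is locally finite, and its stabilizer acts cocompactly on it. Two hyperplanes \emph{cross} if they are distinct and meet. For normal vectors $u,u'$, this means that $\la u,u'\ra^2<q(u)q(u')$.

\begin{defi}
Let $\Gamma$ be a finite index subgroup of $\Gamma_q$. Consider the space of faithful representations $\Gamma\to\SL(V)$ whose image divides an element of $\Conv$. Its quotient by conjugation is the \emph{moduli space} of $\Gamma$. A \emph{deformation} of $\Gamma$ is a representation joined to the inclusion by a path in this space.
\end{defi}

A conjugate of a deformation by an element of $\SL(V)$ is a deformation, and so is its restriction to a finite index subgroup.

\subsection{Koszul's theorem}

\begin{theo}[Koszul \cite{Kos}]\label{koszul}
Let $N$ be a compact connected affine manifold carrying a smooth closed $1$-form whose covariant derivative is positive definite. Then the developing map of $N$ is a diffeomorphism onto a convex open set that contains no line.
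\end{theo}

We need a version with less regularity. Call a function $F$ on an affine manifold \emph{strongly convex} if, near each point and in an affine chart, $F(z)-c|z|^2$ is convex for some $c>0$.

\begin{lemm}\label{smooth}
The conclusion of Theorem \ref{koszul} holds if the universal cover of $N$ carries a strongly convex $C^1$ function $F$ that each deck transformation changes by a constant.
\end{lemm}

\begin{proof}
Take a finite smooth partition of unity $(\chi_i)$ subordinate to affine charts of $N$. In the $i$-th chart, let $F_i$ be a mollification of a local determination of $F$. The difference $F_i-F$ does not depend on the determination. The function $\widetilde F=F+\sum\chi_i(F_i-F)$ is locally equal to $\sum\chi_iF_i$, so it is smooth, and
\[
\Hess\widetilde F=\sum\chi_i\Hess F_i+\sum\big(2\,d\chi_i\cdot d(F_i-F)+(F_i-F)\Hess\chi_i\big).
\]
As the mollification parameter tends to $0$, the first sum remains uniformly positive definite. The second tends uniformly to $0$, because $F$ is $C^1$. We apply Theorem \ref{koszul} to $d\widetilde F$.
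\end{proof}

\section{Presentation of the results}\label{results}

\subsection{Generic rational polyhedra}

\begin{defi}
A \emph{generic rational polyhedron} is a set
\[
P=\{[x]\in\PP\mid\la x,v_i\ra\leqslant0,\ i=1,\dots,m\}
\]
contained in $\HH^n$ and with nonempty interior, such that:
\begin{itemize}
\item each $v_i$ lies in $k^{n+1}$ and defines a face of codimension $1$;
\item every family of at most $n+1$ of the $v_i$ has an invertible Gram matrix.
\end{itemize}
\end{defi}

These polyhedra are dense among the convex bodies contained in $\HH^n$. We fix one of them.

\begin{defi}
A \emph{state} is a subset $I\subset\{1,\dots,m\}$, possibly empty, such that the Gram matrix of $(v_i)_{i\in I}$ is positive definite. We write $\St$ for the finite set of states. An index $j$ is \emph{available} at $I$ if $I\cup\{j\}$ is a state. We then write $I\sd j$ for the state obtained by adding $j$ to $I$ if $j\notin I$, and by removing it otherwise.
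\end{defi}

Thus a state is a set of faces whose hyperplanes meet in $\HH^n$. They need not meet in $P$.

\begin{nota}
If $q$ is positive definite on a subspace $E$, we write $\pi_E$ for the orthogonal projection onto $E$, and for $\lambda>0$ we set
\[
D_E=D_E(\lambda)=\Id+(\lambda-1)\pi_E .
\]
If $E$ and $E'$ are orthogonal, then $D_{E\oplus E'}=D_ED_{E'}$. For a hyperplane $H$ with normal vector $u$ we set $D_H=D_{\R u}$. This is the bending matrix of $H$.

For a state $I$, let $V_I$ be the span of $(v_i)_{i\in I}$ and let $D_I=D_{V_I}$. For $j$ available at $I$, set
\[
u_{I,j}=v_j-\pi_{V_{I\setminus\{j\}}}(v_j),
\]
and let $H_{I,j}$ be the rational hyperplane with normal vector $u_{I,j}$. We have $u_{I,j}=u_{I\sd j,j}$, and
\begin{equation}\label{step}
D_{I\cup\{j\}}=D_I\,D_{H_{I,j}}\qquad\text{if } j\notin I.
\end{equation}
\end{nota}

Genericity is used through the following lemma.

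\begin{lemm}\label{linear}
Let $J$ be a set of indices available at a state $I$.
\begin{enumerate}
\item If the Gram matrix of $(u_{I,j})_{j\in J}$ is positive semidefinite, then $I\cup J$ is a state.
\item If $I\cup J$ is a state, then $(u_{I,j})_{j\in J}$ is a basis of $V_{I\cup J}\cap V_{I\setminus J}^\perp$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The span of $(v_i)_{i\in I\cup J}$ is the orthogonal sum of $V_I$ and of the span of the $u_{I,j}$ with $j\in J\setminus I$. So $q\geqslant0$ on it. By genericity, every subfamily of at most $n+1$ of these $v_i$ has a positive definite Gram matrix. This is impossible for $n+1$ vectors. Hence $|I\cup J|\leqslant n$, and $I\cup J$ is a state.

(2) The vectors lie in the given subspace, which has dimension $|J|$. Those with $j\in J\cap I$ are nonzero multiples of distinct vectors of the basis of $V_I$ dual to $(v_i)_{i\in I}$. The others are congruent to $v_j$ modulo $V_I$. The family is therefore independent.
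\end{proof}

\subsection{Statement of the result}

\begin{theo}\label{main}
Let $P$ be a generic rational polyhedron. There are vectors $x_1,\dots,x_m\in\C$, depending only on $P$, with the following property. Every finite index subgroup $\Lambda$ of $\Gamma_q$ contains a torsion-free finite index subgroup $\Gamma$ having representations $\rho_\lambda\colon\Gamma\to\SL(V)$, $\lambda>0$, such that:
\begin{enumerate}
\item $\rho_1$ is the inclusion, and the coefficients of each $\rho_\lambda(\gamma)$ belong to $k[\lambda,\lambda^{-1}]$;
\item $\rho_\lambda(\Gamma)$ lies in the group generated by the $D_I(\lambda)\,\Lambda\,D_I(\lambda)^{-1}$, $I\in\St$;
\item $\rho_\lambda$ is faithful, its image divides a set $\Omega_\lambda\in\Conv$, and $\Omega_{1/\lambda}=\Omega_\lambda^*$;
\item $P\subset\Omega_\lambda\subset\{[z]\mid\la z,v_i+\lambda x_i\ra<0,\ i=1,\dots,m\}$.
\end{enumerate}
In particular each $\rho_\lambda$ is a deformation of $\Gamma$, and $\Omega_\lambda$ tends to $P$ as $\lambda\to0$ and to $P^*$ as $\lambda\to\infty$.
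\end{theo}

\begin{coro}\label{dense}
Let $\Lambda$ be a group commensurable with $\Gamma_q$, and let $\U$ be a nonempty open subset of $\Conv$. There is a deformation $\rho$ of a torsion-free finite index subgroup of $\Lambda$ whose image divides a set $\Omega\in\U$. The set $\Omega$ is strictly convex with $C^1$ boundary. One can require the image of $\rho$ to be Zariski dense in $\SL(V)$ and contained in $\SL_{n+1}(\OO)$.
\end{coro}

A single structure can even display any finite list of shapes, seen from different base points.

\begin{coro}\label{universal}
Let $\U_1,\dots,\U_r$ be nonempty open subsets of $\Conv$. There is a set $\Omega$, divided by a deformation of a finite index subgroup of $\Lambda$, which has a projective image in each $\U_i$.
\end{coro}

\begin{rema}
By Benz\'ecri \cite{Bz}, the space of pointed properly convex open sets modulo projective transformations is compact. Corollary \ref{universal} thus gives, for every $\varepsilon>0$, one closed manifold whose pointed universal covers are $\varepsilon$-dense in that space.
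\end{rema}

\begin{rema}
The passage to finite index subgroups cannot be avoided; see \S\ref{tetra}. The hypothesis on $\Lambda$ provides a dense set of closed totally geodesic hypersurfaces. We make no claim about other lattices.
\end{rema}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{dense}]
We may assume that $\Lambda\subset\Gamma_q$ and that $\U$ contains no ellipsoid. Since $\SL_{n+1}(\Q)$ is dense in $\SL(V)$, some $a\in\SL_{n+1}(\Q)$ sends the closure of an element of $\U$ into $\HH^n$. Then $a\U$ contains a generic rational polyhedron $P$.

Choose a rational $\lambda>0$ so small that every element of $\Conv$ satisfying the inclusions (4) of Theorem \ref{main} lies in $a\U$. This choice does not involve $\Lambda$. Let $d\geqslant1$ be an integer such that all the matrices $dD_I(\lambda)^{\pm1}$ have coefficients in $\OO$. Replace $\Lambda$ by its subgroup of elements congruent to $\Id$ modulo $d^2$, and apply Theorem \ref{main}. We get $\Omega_\lambda\in a\U$, and $\rho_\lambda(\Gamma)\subset\SL_{n+1}(\OO)$ by (2).

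The deformation $a^{-1}\rho_\lambda a$ divides $a^{-1}\Omega_\lambda\in\U$. As $a$ is rational, it sends a finite index subgroup of $\Gamma$ into $\SL_{n+1}(\OO)$. The remaining assertions follow from Theorem \ref{benoist}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{universal}]
By Corollary \ref{dense} and induction, it suffices to show that two nonempty $\SL(V)$-invariant open subsets $\U_+,\U_-$ of $\Conv$ meet. Let $(\gamma_t)$ be a group of hyperbolic translations of $\HH^n$, with attracting point $p_+$ and repelling point $p_-$.

In an affine chart, the $\varepsilon$-neighbourhood of a polyhedron coincides with a round ball near some boundary point. So $\U_\pm$ contains a set $\Omega_\pm$ that coincides with $\HH^n$ near $p_\mp$. Its closure meets the tangent hyperplane at $p_\mp$ only at that point. Hence, for $t$ large, $\gamma_{\pm t}\Omega_\pm$ coincides with $\HH^n$ outside an arbitrarily small neighbourhood of $p_\pm$.

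Fix a hyperplane orthogonal to the axis. Let $\Theta_t$ be equal to $\gamma_t\Omega_+$ on the side of $p_+$ and to $\gamma_{-t}\Omega_-$ on the side of $p_-$. For $t$ large, $\Theta_t$ is connected and locally convex, so it belongs to $\Conv$. Since $\gamma_{\mp t}\Theta_t\to\Omega_\pm$, it eventually lies in $\U_+\cap\U_-$.
\end{proof}

\section{Proof of the results}\label{proof}

\subsection{Plan of the proof of Theorem \ref{main}}

There are six steps.
\begin{enumerate}
\item In \S\ref{sfan} we describe the local model, which is the nearest point subdivision of a simplicial cone.
\item In \S\ref{ssep} we find a finite index subgroup $\Delta$ of $\Lambda$ for which the translates of the hyperplanes $H_{I,j}$ cross only in the expected way.
\item In \S\ref{swalls} we deduce that the translates through any point look like the local model.
\item In \S\ref{slabel} we label the regions of $\HH^n$ by states and matrices. This defines $\Gamma$, $\rho_\lambda$ and a developing map.
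\item In \S\ref{sconv} we prove that this map is injective with properly convex image.
\item In \S\ref{send} we locate the image.
\end{enumerate}

\subsection{The fan of a simplicial cone}\label{sfan}

Let $(w_j)_{j\in J}$ be any basis of a positive definite subspace $E$ of $V$. For $T\subset J$ and $j\in J$, let $E_T$ be the span of $(w_i)_{i\in T}$, and set $w_{T,j}=w_j-\pi_{E_{T\setminus\{j\}}}(w_j)$. Define
\[
C_T=\{y\in V\mid \la y,w_{T,j}\ra\geqslant0\text{ for }j\in T,\quad \la y,w_{T,j}\ra\leqslant0\text{ for }j\in J\setminus T\}.
\]

\begin{lemm}\label{fan}
The cones $C_T$ cover $V$ and have disjoint interiors. The cones $C_T$ and $C_{T\sd j}$ have the same face in the hyperplane $w_{T,j}^\perp$. For every $\lambda>0$, the maps $D_{E_T}(\lambda)|_{C_T}$ fit together into a homeomorphism of $V$.
\end{lemm}

\begin{proof}
Let $(w_j^*)$ be the dual basis of $E$. The cone generated by the $-w_j^*$ is the polar in $E$ of the cone generated by the $w_j$. By Moreau's decomposition \cite{Mor}, each vector of $E$ is, in a unique way, the sum of two orthogonal vectors taken in these two cones. They are its nearest points in the two cones. Orthogonality means that no index $j$ occurs in both summands. So the map
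\[
\Phi\colon E^\perp\times\R^J\to V,\qquad \Phi(e,t)=e+\sum_{t_j>0}t_jw_j+\sum_{t_j<0}t_jw_j^*
\]
is a bijection. It is linear on each orthant, hence a homeomorphism.

On the orthant where $t_j\geqslant0$ for $j\in T$ and $t_j\leqslant0$ for $j\notin T$, the product $\la\Phi(e,t),w_{T,j}\ra$ equals $t_j\,q(w_{T,j})$ if $j\in T$, and $t_j$ otherwise. So $\Phi$ maps this orthant onto $C_T$, face by face. This proves the first two assertions. Finally $w_j^*\perp E_T$ for $j\notin T$. In the coordinates $(e,t)$, the maps $D_{E_T}(\lambda)|_{C_T}$ therefore multiply the positive $t_j$ by $\lambda$ and leave everything else unchanged.
\end{proof}

\begin{rema}\label{signs}
Replacing $w_j$ by $-w_j$ changes the sign of the vectors $w_{T,j}$. It changes neither the other vectors $w_{T,i}$ nor the subspaces $E_T$. We thus obtain $2^{|J|}$ fans that use the same hyperplanes and the same matrices. This is what will allow the construction to close up.
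\end{rema}

\subsection{The separation lemma}\label{ssep}

\begin{prop}\label{sep}
Let $\A$ be a finite set of rational hyperplanes, $O$ a compact subset of $\HH^n$, and $\Lambda$ a finite index subgroup of $\Gamma_q$. There is a torsion-free finite index subgroup $\Delta$ of $\Lambda$ such that, for all $H,K\in\A$ and $\gamma\in\Delta$:
\begin{enumerate}
\item[(a)] if $\gamma H$ meets $H\cup O$, then $\gamma$ fixes the normal vectors of $H$;
\item[(b)] if $\gamma K$ meets $H$, there is $\delta\in\Delta$ with $\delta H=H$ and $\delta K=\gamma K$.
\end{enumerate}
\end{prop}

In other words, the hypersurfaces defined by $\A$ in $\HH^n/\Delta$ are embedded, and any two of them have only the expected intersection. Property (b) does not pass to finite index subgroups, so we cannot treat the pairs one at a time. The proposition is a form of the connected intersection theorems of \cite{HW,She}. We give a proof, which follows the imitator method of \cite{She} and the congruence argument of \cite{BHW}.

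\subsubsection{The cube complex}

Add to $\A$ the hyperplanes of the faces of a rational polyhedron whose interior contains a compact fundamental domain of $\Gamma_q$. Let $\mathcal H$ be the union of the $\Gamma_q$-orbits of all these hyperplanes. It cuts $\HH^n$ into bounded regions.

Sageev's construction then gives a locally finite $\mathrm{CAT}(0)$ cube complex $X$ on which $\Gamma_q$ acts properly and cocompactly \cite{Sag95,Sag97,BHW}. The hyperplanes of $X$ are in equivariant bijection with $\mathcal H$, and two of them cross in $X$ if and only if they cross in $\HH^n$.

We use the graph distance on the vertices of $X$. For $K\in\mathcal H$, let $N(K)$ be the set of endpoints of the edges dual to $K$. It has two \emph{sides}. We recall three standard facts.
\begin{enumerate}
\item[(F1)] Two distinct edges at a vertex are dual to distinct hyperplanes. If these cross, the edges span a square.
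\item[(F2)] Two vertices on one side of $N(K)$ are joined, within that side, by a path whose edges are dual to hyperplanes crossing $K$.
\item[(F3)] The distance from a vertex to $N(K)$ is the number of hyperplanes separating it from $N(K)$. It is therefore unchanged along an edge whose hyperplane crosses $K$.
\end{enumerate}

For each $H\in\A$, choose a side $Y_H$ of $N(H)$ and a vertex $y_H\in Y_H$. Call a pair $(H,K)\in\mathcal H^2$ \emph{close} if $d(N(H),N(K))\leqslant R$. We fix $R\geqslant4\max_{H,K\in\A}d(y_H,y_K)$ so large that $(H,K)$ is close whenever $H\in\A$ and $K$ meets $O$. Two hyperplanes that meet are close.

\begin{lemm}\label{congruence}
There is a torsion-free finite index subgroup $G$ of $\Gamma_q$ such that, for $H,K\in\mathcal H$ and $g\in G$:
\begin{enumerate}
\item[(i)] if $(H,gH)$ is close, then $g$ fixes the normal vectors of $H$;
\item[(ii)] if $(H,K)$ is close and $gK$ crosses $H$, then $K$ crosses $H$.
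\end{enumerate}
\end{lemm}

\begin{proof}
Choose normal vectors $\pm u_H\in\OO^{n+1}$ in a $\Gamma_q$-invariant way. There are finitely many orbits of close pairs, so their products $\pm\la u_H,u_K\ra$ form a finite subset of $\OO$. Take an integer $p\geqslant3$ modulo which these numbers are distinct. Let $G$ be the principal congruence subgroup of level $p$.

If $(H,K)$ and $(H,gK)$ are both close, then $\la u_H,gu_K\ra=\la u_H,u_K\ra$, since the two numbers are congruent. This gives (ii). For $K=H$ it gives $q(gu_H-u_H)=0$. As $q$ is anisotropic over $k$, this proves (i).
\end{proof}

\subsubsection{Compatible retractions}

Let $G_H$ be the stabilizer of $H$ in $G$. By (i) it preserves the sides of $N(H)$.

\begin{lemm}\label{retraction}
For each $H\in\A$ there are a finite index subgroup $G^H$ of $G$, containing $G_H$, and a retraction $r_H\colon G^H\to G_H$ with the following property. Let $K\in\A$ and $g\in G^H$. If $gK=K$, or if $gK$ crosses $H$, then $r_H(g)K=gK$.
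\end{lemm}

\begin{proof}
The \emph{colour} of an edge of $X$ is the $G$-orbit of its hyperplane. By (F1) and (i), each vertex lies on at most one edge of each colour. By (F1), an edge starting in $Y_H$ stays in $Y_H$ exactly when its hyperplane crosses $H$.

A colour $s$ defines an involution of $Y_H$. It exchanges the endpoints of each edge of colour $s$ in $Y_H$, and fixes the other vertices. This involution commutes with $G_H$.

Suppose that the colours $s$ and $t$ contain hyperplanes that cross each other. By (ii), whenever two edges of $Y_H$ with these colours share a vertex, their hyperplanes cross. By (F1) they span a square, which lies in $Y_H$. So the orbits of the two involutions are points, single edges and squares, and the involutions commute.

Given an edge path from $x$ to $x'$ in $X$, apply successively the involutions of its colours. Since $X$ is simply connected, the resulting permutation $T(x,x')$ of $Y_H$ depends only on $x$ and $x'$. We let it act on the right. It commutes with $G_H$, and $T(gx,gx')=T(x,x')$ for $g\in G$. For a vertex $x$ of $X$, set
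\[
f(x)=y_H\cdot T(y_H,x).
\]
The map $f$ is the identity on $Y_H$, by (F2). It sends each edge to a vertex or to an edge of the same colour.

The rule $g\mapsto T(y_H,gy_H)$ is a right action of $G$ on the finite set $G_H\backslash Y_H$. Let $G^H$ be the stabilizer of the class of $y_H$. It contains $G_H$. Since $G$ acts freely on $X$, each $g\in G^H$ determines a unique $r_H(g)\in G_H$ with $f(gy_H)=r_H(g)y_H$. For every vertex $x$ we then have
\[
f(gx)=f(gy_H)\cdot T(y_H,x)=r_H(g)f(x).
\]
Hence $r_H$ is a homomorphism, equal to the identity on $G_H$.

Now let $K$ and $g$ be as in the statement. As $f$ does not increase distances and fixes $y_H$, we have $d(f(y_K),y_K)\leqslant2d(y_H,y_K)\leqslant R/2$. There is a vertex $x\in gY_K$ such that
\[
d(f(x),N(gK))\leqslant R/2 .
\]
Indeed, take $x=y_K$ if $gK=K$, and take $x\in Y_H\cap gY_K$ if $gK$ crosses $H$.

Join $x$ to $gy_K$ by a path as in (F2), and follow its image under $f$. Consider an edge of the image that starts within distance $R/2$ of $N(gK)$. Its hyperplane is close to $gK$, and has a $G$-translate that crosses $gK$. By (ii) it crosses $gK$ itself, so by (F3) the distance to $N(gK)$ does not change along this edge. By induction, $f(gy_K)$ is within distance $R/2$ of $N(gK)$.

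But $f(gy_K)=r_H(g)f(y_K)$ is also within distance $R/2$ of $N(r_H(g)K)$. So the hyperplanes $gK$ and $r_H(g)K$ are close, and by (i) they are equal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sep}]
Let $G_1=\Lambda\cap\bigcap_{H\in\A}G^H$. For a finite sequence $H_1,\dots,H_l$ in $\A$, consider the set of $g\in G_1$ such that
\[
r_{H_1}(g),\quad r_{H_2}r_{H_1}(g),\quad\dots,\quad r_{H_l}\cdots r_{H_1}(g)
\]
all lie in $G_1$. It is obtained by taking successive preimages of $G_1$ under homomorphisms, so it is a finite index subgroup. Let $\Delta$ be the intersection of these subgroups over all sequences. By construction $r_H(\Delta)\subset\Delta$ for every $H\in\A$.

Lemma \ref{retraction} gives $r_H(G^H\cap G_K)\subset G_K$. So the $i$-th element of the list above lies in $G_{H_1}\cap\dots\cap G_{H_i}$. If $H_{i+1}$ already occurs among $H_1,\dots,H_i$, then $r_{H_{i+1}}$ fixes this element, and $H_{i+1}$ can be deleted from the sequence. Only the finitely many sequences without repetition matter, so $\Delta$ has finite index.

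Property (a) follows from (i). For (b), if $\gamma K$ crosses $H$ we take $\delta=r_H(\gamma)$. If $\gamma K=H$, the pair $(K,\gamma K)$ is close, so $\gamma K=K$ and we take $\delta=\Id$.
\end{proof}

\subsection{The walls through a point}\label{swalls}

Let $\A$ be the set of all the hyperplanes $H_{I,j}$, and let $O$ be the closed $1$-neighbourhood of $P$ in $\HH^n$. Let $\Delta$ be given by Proposition \ref{sep}, and let $\W=\Delta\A$. This is a locally finite family of hyperplanes.

\begin{defi}
A \emph{wall of the state $I$, of type $j$}, is a hyperplane $\delta H_{I,j}$ with $\delta\in\Delta$. Its \emph{vector} is $\delta u_{I,j}$.
\end{defi}

By (a), the vector is well defined, and distinct walls of $I$ of the same type are disjoint. The walls of type $j$ of $I$ and of $I\sd j$ are the same, with the same vectors. Properties (a) and (b) together give the following.
\begin{enumerate}
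\item[($*$)] If two walls of $I$, of types $i$ and $j$, meet, then a single $\delta\in\Delta$ sends $u_{I,i}$ and $u_{I,j}$ to their vectors.
\end{enumerate}
In particular a wall of $I$ has only one type. Otherwise $u_{I,i}$ and $u_{I,j}$ would be proportional for some $i\neq j$, which Lemma \ref{linear} forbids.

Fix $x\in\HH^n$. For a state $I$, let $J(I)$ be the set of types of the walls of $I$ that pass through $x$.

\begin{lemm}\label{walls}
Let $I$ be a state, $J=J(I)$ and $A=I\setminus J$. Then $A\cup J$ is a state, and there is a linear isometric embedding
\[
\iota\colon V_{A\cup J}\cap V_A^\perp\to x^\perp
\]
with the following property. For every $T\subset J$ we have $J(A\cup T)=J$, and the wall of $A\cup T$ of type $j$ through $x$ has vector $\iota(u_{A\cup T,j})$.
\end{lemm}

\begin{proof}
By ($*$), the vectors of the walls of $I$ through $x$ have the same Gram matrix as $(u_{I,j})_{j\in J}$. They lie in the Euclidean space $x^\perp$, so this matrix is positive semidefinite. By Lemma \ref{linear}, the set $I\cup J=A\cup J$ is a state, and there is a unique isometric embedding $\iota$ sending each $u_{I,j}$, $j\in J$, to the vector of the corresponding wall. This proves the assertion for the state $I$ itself.

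Every state $A\cup T$ is reached from $I$ by changing one index of $J$ at a time. By induction it suffices to treat $I'=I\sd j$ with $j\in J$. The wall of type $j$ is common to $I$ and $I'$. Let $i\in J\setminus\{j\}$. It is available at $I'$, because $I'\cup\{i\}\subset A\cup J$. By ($*$), some $\delta\in\Delta$ agrees with $\iota$ on $u_{I,i}$ and $u_{I,j}$. By Lemma \ref{linear}(2), these two vectors span the plane
\[
V_{I\cup\{i,j\}}\cap V_{I\setminus\{i,j\}}^\perp,
\]
which also contains $u_{I',i}$. Hence $\iota(u_{I',i})=\delta u_{I',i}$. This is the vector of a wall of $I'$ of type $i$, and it is orthogonal to $x$. So $J(I)\subset J(I')$. Exchanging the roles of $I$ and $I'$ gives equality.
\end{proof}

\subsection{The labelling and the representations}\label{slabel}

Fix $\lambda>0$. Each $H\in\W$ defines an involution $\tau_H$ of $\St\times\GL(V)$:
\[
\tau_H(I,g)=
\begin{cases}
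(I\cup\{j\},\ gD_H)&\text{if $H$ is a wall of $I$ of type $j\notin I$,}\\
(I\setminus\{j\},\ gD_H^{-1})&\text{if $H$ is a wall of $I$ of type $j\in I$,}\\
(I,\ g)&\text{if $H$ is not a wall of $I$.}
\end{cases}
\]
Call a point of $\HH^n$ \emph{regular} if it lies on no hyperplane of $\W$.

\begin{defi}
A \emph{labelling} of an open set $B\subset\HH^n$ is a locally constant map $(\ell,g)$ from the regular points of $B$ to $\St\times\GL(V)$ with the following property. Near each point of $B$ that lies on exactly one $H\in\W$, its two values are exchanged by $\tau_H$.
\end{defi}

If $B$ is connected, a labelling is determined by its value at one regular point. We also regard $\ell$ and $g$ as functions on the cone over $B$.

\begin{lemm}\label{local}
Let $B$ be a ball centred at $x$ that meets only those hyperplanes of $\W$ which contain $x$. Every value $(I,g_0)$ at a regular point $y_0\in B$ extends to a labelling $(\ell,g)$ of $B$. The map $y\mapsto g(y)y$ extends to a homeomorphism from the cone over $B$ onto an open subset of $V$.
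\end{lemm}

\begin{proof}
Take $J$, $A$ and $\iota$ as in Lemma \ref{walls}, and let $T_0=I\cap J$. For signs $\epsilon_j=\pm1$, apply \S\ref{sfan} to the vectors $w_j=\epsilon_j\,\iota(u_{A,j})$, $j\in J$. For $T\subset J$, the space $V_{A\cup T}$ is the orthogonal sum of $V_A$ and of the span of $(u_{A,i})_{i\in T}$. Therefore
\[
w_{T,j}=\epsilon_j\,\iota(u_{A\cup T,j}).
\]
By Lemma \ref{walls}, the hyperplanes bounding $C_T$ are exactly the walls of the state $A\cup T$ that meet $B$. By Remark \ref{signs}, we can choose the signs so that $y_0\in C_{T_0}$. To the regular points of $B\cap C_T$ we assign the value
\[
\big(A\cup T,\ g_0\,D_{E_{T_0}}^{-1}D_{E_T}\big).
\]

Let $z\in B\cap C_T$ lie on exactly one $H\in\W$. If $H$ is not a wall of $A\cup T$, then $z$ is interior to $C_T$, and the value is the same on both sides of $H$. If $H$ is a wall of $A\cup T$ of type $j$, then $z$ is interior to the face common to $C_T$ and $C_{T\sd j}$. Assuming, by symmetry, that $j\notin T$, we have $D_{E_{T\cup\{j\}}}=D_{E_T}D_H$. In both cases the two values are exchanged by $\tau_H$, so we have defined a labelling. The last assertion follows from Lemma \ref{fan}.
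\end{proof}

By Lemma \ref{local}, labellings form a locally constant sheaf on $\HH^n$, which is simply connected. So every value at a regular point extends to a unique labelling of $\HH^n$. Fix a regular point $o$ in the interior of $P$, and let $(\ell,g_\lambda)$ be the labelling with value $(\varnothing,\Id)$ at $o$. The formula
\[
\varphi_\lambda(y)=g_\lambda(y)\,y
\]
defines a piecewise linear local homeomorphism $\varphi_\lambda\colon\C\to V$ that commutes with positive scalars.

The first component of a labelling depends only on its own value at $o$, and not on $\lambda$. There are thus exactly $|\St|$ possible first components, and $\Delta$ permutes them. We define $\Gamma$ to be the stabilizer of $\ell$ in $\Delta$. It is torsion-free, of finite index in $\Lambda$, and independent of $\lambda$.

Let $\gamma\in\Gamma$. Since $D_{\gamma H}\,\gamma=\gamma D_H$, the map $y\mapsto(\ell(y),g_\lambda(\gamma y)\gamma)$ is a labelling. Set
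\[
\rho_\lambda(\gamma)=g_\lambda(\gamma o)\,\gamma .
\]
By uniqueness, $g_\lambda(\gamma y)\gamma=\rho_\lambda(\gamma)g_\lambda(y)$ for every regular $y$. It follows that $\rho_\lambda$ is a homomorphism and that
\begin{equation}\label{equivariance}
\varphi_\lambda(\gamma y)=\rho_\lambda(\gamma)\,\varphi_\lambda(y).
\end{equation}

\begin{proof}[Proof of points (1) and (2) of Theorem \ref{main}]
Each $g_\lambda(y)$ is a product of matrices $D_H(\lambda^{\pm1})$, where the hyperplanes and the signs do not depend on $\lambda$. This gives (1).

For (2), let $L$ be the group generated by the $D_I\Lambda D_I^{-1}$, and set $h(y)=g_\lambda(y)D_{\ell(y)}^{-1}$. Suppose that we cross a wall $\delta H_{I,j}$ from the state $I$ to the state $I'=I\sd j$. By \eqref{step}, the matrix $g_\lambda$ is multiplied on the right by $\delta D_I^{-1}D_{I'}\delta^{-1}$. So $h$ is multiplied on the right by
\[
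(D_I\,\delta\,D_I^{-1})(D_{I'}\,\delta^{-1}D_{I'}^{-1})\in L .
\]
As $h(o)=\Id$, all the values of $h$ lie in $L$. For $\gamma\in\Gamma$ we have $\ell(\gamma o)=\varnothing$, hence $\rho_\lambda(\gamma)=h(\gamma o)\gamma\in L$. In particular $\rho_\lambda$ takes its values in $\SL(V)$.
\end{proof}

\subsection{The convexity lemma}\label{sconv}

Let $g^*$ denote the adjoint of $g$ for $\la\cdot,\cdot\ra$. The automorphism $g\mapsto(g^*)^{-1}$ of $\GL(V)$ sends $D_H(\lambda)$ to $D_H(1/\lambda)$ and fixes $\Gamma$. Therefore
\begin{equation}\label{adjoint}
g_{1/\lambda}(y)=(g_\lambda(y)^*)^{-1},\qquad\rho_{1/\lambda}(\gamma)=(\rho_\lambda(\gamma)^*)^{-1}.
\end{equation}

\begin{lemm}\label{convex}
The map $\varphi_\lambda$ is a homeomorphism from $\C$ onto a convex open cone that contains no line. Moreover
\begin{equation}\label{negative}
\la\varphi_\lambda(x),\varphi_{1/\lambda}(y)\ra<0\qquad\text{for all }x,y\in\C.
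\end{equation}
\end{lemm}

\begin{proof}
Give $\C$ the affine structure whose developing map is $\varphi_\lambda$. By \eqref{equivariance}, the group $\Gamma$ and the homothety of ratio $2$ act on it by affine transformations. The quotient of $\C$ by the group they generate is a compact affine manifold.

Consider a region of $\C$ cut out by $\W$, on which $g_\lambda$ has the constant value $g$. In the affine coordinate $z=gy$, the function $q$ becomes the Lorentzian quadratic form $z\mapsto q(g^{-1}z)$. By \eqref{adjoint}, its differential at $y$ is
\begin{equation}\label{gradient}
\xi\longmapsto2\la y,g^{-1}\xi\ra=2\la\varphi_{1/\lambda}(y),\xi\ra .
\end{equation}
The right-hand side is continuous on the whole of $\C$. So $q$ is a $C^1$ function for the new affine structure.

For a Lorentzian form $q'$, on a component of $\{q'<0\}$, the function $-\log(-q')$ has positive definite Hessian and the function $\sqrt{-q'}$ is concave. A $C^1$ function of one variable that is convex on each of finitely many consecutive intervals is convex. Our subdivision is locally finite, and polyhedral in the affine charts. Hence $F=-\log(-q)$ is strongly convex for the new structure, and $\sqrt{-q}$ is locally concave.

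The function $F$ is invariant under $\Gamma$, and a homothety changes it by a constant. Lemma \ref{smooth} shows that $\varphi_\lambda$ is a homeomorphism onto a convex open set containing no line. This set is a cone by homogeneity.

On this cone the function $f=\sqrt{-q}\circ\varphi_\lambda^{-1}$ is $C^1$, positive, concave and homogeneous of degree $1$. Hence $df_z(z')\geqslant f(z')>0$ for any two of its points $z,z'$. For $z=\varphi_\lambda(y)$ and $z'=\varphi_\lambda(x)$, formula \eqref{gradient} turns this into \eqref{negative}.
\end{proof}

\begin{proof}[Proof of point (3) of Theorem \ref{main}]
Let $\Omega_\lambda\in\Conv$ be the image of $\varphi_\lambda(\C)$ in $\PP$. The map $\varphi_\lambda$ induces an equivariant homeomorphism $\HH^n\to\Omega_\lambda$. So $\rho_\lambda$ is faithful and discrete, and its image divides $\Omega_\lambda$.

Since $\Omega_{1/\lambda}$ is open, \eqref{negative} gives $\Omega_{1/\lambda}\subset\Omega_\lambda^*$. By \eqref{adjoint}, the discrete group $\rho_{1/\lambda}(\Gamma)$ preserves $\Omega_\lambda^*$, so it acts properly on it. The image of $\Omega_{1/\lambda}$ in the quotient is open and compact, and this quotient is connected and Hausdorff. Hence $\Omega_{1/\lambda}=\Omega_\lambda^*$.
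\end{proof}

\subsection{Position of the convex set}\label{send}

\begin{proof}[Proof of point (4) of Theorem \ref{main}]
For each $i$, choose $x_i\in\C$ above a point of the interior of the $i$-th face of $P$ that lies on no hyperplane of $\A$ other than $H_{\varnothing,i}$. Multiply $x_i$ by a large positive number, so that the points $[x_i+tv_i]$, $0<t\leqslant1$, lie in $O$ and on no hyperplane of $\A$. These choices depend only on $P$.

By property (a), the only hyperplanes of $\W$ that meet $O$ belong to $\A$, and the only walls of the state $\varnothing$ that meet $O$ are the $H_{\varnothing,i}$. The labelling is therefore equal to $(\varnothing,\Id)$ at every regular point of $P$. So $\varphi_\lambda$ is the identity above $P$, and $P\subset\Omega_\lambda$.

We reach $x_i+v_i$ from the interior of $P$ by crossing the single hyperplane $H_{\varnothing,i}$. Hence
\[
\varphi_{1/\lambda}(x_i+v_i)=D_{H_{\varnothing,i}}(1/\lambda)\,(x_i+v_i)=x_i+\lambda^{-1}v_i .
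\]
By \eqref{negative}, every $[z]\in\Omega_\lambda$ satisfies $\la z,v_i+\lambda x_i\ra<0$. This proves (4).

As $\lambda\to0$, every accumulation point of points of $\Omega_\lambda$ satisfies the inequalities that define $P$. So $\Omega_\lambda\to P$. By (3) and the continuity of polarity, $\Omega_\lambda\to P^*$ as $\lambda\to\infty$. This completes the proof of Theorem \ref{main}.
\end{proof}

\section{Examples}\label{examples}

\subsection{Around a face of codimension 2}

Suppose that the faces $1$ and $2$ of $P$ meet with angle $\theta$. Around their intersection, the states $\varnothing$, $\{1\}$, $\{1,2\}$, $\{2\}$ occupy sectors of angles $\theta$, $\frac\pi2$, $\pi-\theta$, $\frac\pi2$. The bending equation around this stratum is
\[
D_{H_{\varnothing,1}}D_{H_{\{1\},2}}=D_{\{1,2\}}=D_{H_{\varnothing,2}}D_{H_{\{2\},1}} .
\]
When the state $\varnothing$ occupies the supplementary sector, the angles are $\pi-\theta$, $\frac\pi2$, $\theta$, $\frac\pi2$, and the equation is unchanged. For $\theta=\frac\pi2$ the four walls lie in two hyperplanes, and we recover two commuting bendings. For any other angle they lie in four distinct hyperplanes.

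\subsection{A rigid tetrahedron, and integral examples}\label{tetra}

The compact hyperbolic Coxeter tetrahedron $[4,3,5]$ has three right dihedral angles. By \cite{Mar}, its moduli space as a mirror polyhedron is a single point. Its reflection group is arithmetic of simplest type over $\Q(\sqrt5)$ \cite{Vin67}. By Corollary \ref{dense}, the deformations of the finite covers of this one rigid orbifold approximate every convex body of dimension $3$.

The forms $x_1^2+x_2^2-3x_0^2$ and $x_1^2+x_2^2+x_3^2-7x_0^2$ are anisotropic over $\Q$. So for $n=2,3$, the strictly convex sets divided by Zariski dense subgroups of $\SL_{n+1}(\Z)$ are dense in $\Conv$. For every $n$, the form $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$ gives the same statement with $\SL_{n+1}(\Z[\sqrt2])$.

\subsection{Volume}

Give $\Omega_\lambda/\rho_\lambda(\Gamma)$ the Busemann volume of its Hilbert metric.

\begin{prop}
There is $c>0$ such that this volume is at least $c\,|\log\lambda|^n$ for all small $\lambda$.
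\end{prop}

\begin{proof}
The interior of $P$ is a bounded component of the complement of the walls of $\varnothing$. As $\Gamma$ is torsion-free, it embeds in the quotient. Work in an affine chart that contains $\Omega_\lambda$ for all small $\lambda$. The affine functions $t_i^\lambda=-\la\cdot,v_i+\lambda x_i\ra$ are positive on $\Omega_\lambda$, so the Hilbert norm is at least $|dt_i^\lambda|/(2t_i^\lambda)$.

By genericity, exactly $n$ faces meet at a vertex of $P$. The corresponding functions $t_i=t_i^0$ are affine coordinates, in which $P$ contains a cube $[0,a]^n$. On this cube the volume density is at least $c'\prod(t_i+C\lambda)^{-1}$, with $c',C>0$ independent of $\lambda$. Integration gives the bound.
\end{proof}

\subsection{Curvature}

Each $\Omega\in\Conv$ carries the Blaschke metric of its affine sphere. This metric and its derivatives depend continuously on $\Omega$ \cite{BH}. Corollary \ref{dense} therefore transfers any open local property of one affine sphere to a closed manifold. Here is an instance, which contrasts with the nonpositive curvature of the Blaschke metric in dimension $2$.

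\begin{prop}
Let $n\geqslant7$. Every closed arithmetic hyperbolic $n$-manifold of simplest type has a finite cover with a deformation whose Blaschke metric has a plane of positive sectional curvature.
\end{prop}

\begin{proof}
It suffices to find one $\Omega\in\Conv$ with such a plane. Homogeneous examples go back to Tsuji \cite{Tsu}, and we include a computation. For a symmetric $3\times3$ matrix $M$, let $\alpha(M)=e^{\mathsf T}Me$, where $e=(1,1,1)/\sqrt3$. The cone
\[
\{(M,y,z)\mid M\text{ positive definite},\ z>y^2/\alpha(M)\}\subset\R^8
\]
is homogeneous. Up to a constant, the logarithm of its characteristic function is
\[
F=-2\log\det M-\tfrac12\log\alpha(M)-\tfrac32\log\big(z-y^2/\alpha(M)\big).
\]
For a homogeneous cone the level sets of $F$ are the affine spheres \cite{Sas}. So $\Hess F$ is the product of a line with a multiple of the Blaschke metric.

The slice $y=0$ is fixed by an isometry, hence totally geodesic. Up to scale, it is the product of a line with the Hessian metric of $F_0=-\log\det M-\frac14\log\alpha(M)$. At the identity, this last metric is $\tr(XY)+\frac14\alpha(X)\alpha(Y)$. If linear forms are represented by means of the trace, the dual metric is $\tr(AB)-\frac15\alpha(A)\alpha(B)$.

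For a Hessian metric with third derivative $T$, the sectional curvature of the plane $(X,Y)$ has the sign of
\[
|T(X,Y,\cdot)|^2-\la T(X,X,\cdot),T(Y,Y,\cdot)\ra ,
\]
computed in the dual metric. Take $X$ and $Y$ diagonal, traceless and independent. Then $\alpha(X)=\alpha(Y)=0$, and the three forms above are represented by $-2XY$, $-2X^2$ and $-2Y^2$. The expression equals
\[
\tfrac4{45}\big(\tr(X^2)\tr(Y^2)-(\tr XY)^2\big)>0 .
\]
This settles $n=7$. For $n>7$, take the product of the cone with half-lines.
\end{proof}

\end{document}
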